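\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Db}{\mathcal{D}^b}
\newcommand{\Dqc}{\mathcal{D}_{\mathrm{qc}}}
\newcommand{\Perf}{\on{Perf}}
\newcommand{\id}{\on{id}}
\newcommand{\sHom}{\mathcal{H}om}

\title{Square-zero monads and the non-existence of\\ minimal categorical resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

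\begin{document}
\maketitle

\begin{abstract}
Bondal and Orlov expected every singular variety to have a minimal categorical resolution, and Kuznetsov conjectured that strongly crepant categorical resolutions are minimal. We prove that a complex projective scheme has a minimal categorical resolution only if it is smooth. For surfaces with rational singularities, this remains true among resolutions which are linear over the surface. We also disprove the conjecture of Bondal and Orlov that the noncommutative resolution defined by a smooth finite cover is minimal, using torsion free orders on a singular K3 surface. All our resolutions are categories of modules over square-zero extension monads. These monads were used by Segal \cite{Seg18} and Christ \cite{Chr23} to realize autoequivalences as spherical twists. We apply them to nilpotent functors.
\end{abstract}

\tableofcontents

\section*{Introduction}

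Bondal and Orlov \cite{BO02} proposed to resolve a singular variety by a category. Their motivation came from the minimal model program. From dimension three on, a variety need not have a smallest resolution, but one may hope for a smallest resolving category. The notion was developed by Kuznetsov \cite{Kuz08} and Lunts \cite{Lun10}, who proved together that categorical resolutions always exist in characteristic zero \cite{KL15}. For a projective scheme $X$ over $k=\mathbb{C}$, we use the following definitions.
\begin{itemize}
\item A \emph{categorical resolution} of $X$ is a smooth and proper category $\T$ with a fully faithful functor $\pi^*:\Perf(X)\to\T$. It comes with a pushforward functor $\pi_*:\T\to\Db(X)$.
\item A resolution $\T'$ \emph{dominates} $\T$ if there is a fully faithful functor $\T\to\T'$ compatible with the pushforwards. A resolution is \emph{minimal} if it is dominated by all others.
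\end{itemize}
There are three well known predictions about minimal resolutions.
\begin{enumerate}
\item[(A)] A minimal resolution exists \cite[Section 5]{BO02}.
\item[(B)] If $X$ has canonical singularities and $f:A\to X$ is a finite cover with $A$ smooth, then the sheaf of algebras $\mathcal{E}nd_X(f_*\OO_A)$ defines a minimal resolution \cite[Conjecture 5.1]{BO02}.
\item[(C)] A strongly crepant categorical resolution, such as the derived category of a crepant resolution, is minimal \cite[Conjecture 4.10]{Kuz08}.
\end{enumerate}
In \cite{BO02}, a resolution is the bounded derived category of an abelian category of finite homological dimension which has $\Db(X)$ as a Verdier quotient, and no compatibility is required of the embeddings. We read (A) and (C) with the definitions above, and (B) in its original sense.

These predictions motivate much of the work on crepant resolutions by categories; see \cite{VdB23} for a survey and \cite{Kuz08,Abu15,KS23,SNC26} for constructions. We are not aware of an earlier counterexample to any of them. Our main result is that (A) and (C) fail for every singular $X$ to which they apply.

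\begin{introthm}[Theorem \ref{mainthm}]\label{thm1}
Let $X$ be a singular projective scheme. There is a sequence of categorical resolutions of $X$ such that every categorical resolution is dominated by only finitely many of its members. In particular, a projective scheme has a minimal categorical resolution if and only if it is smooth.
\end{introthm}

The members of the sequence are admissible subcategories of derived categories of smooth projective varieties, as required in \cite{Kuz08}.

The construction has a counterpart in the theory of spherical adjunctions. Following Segal \cite{Seg18}, Christ realizes an autoequivalence $M$ of a stable $\infty$-category $\T$ as the twist of the monadic adjunction of the square-zero extension monad $\id\oplus M$, and deduces the properties of this adjunction from those of the monad \cite[Section 4]{Chr23}. In Section \ref{sec2} we use the same monad for a functor with $M\circ M\simeq0$. The category $\T_M$ of modules is then smooth and proper whenever $\T$ is. If $\T$ is a resolution and $M$ takes values in the kernel of $\pi_*$, then $\T_M$ is again a resolution. In Section \ref{sec3} we show that, for suitable $M$, the lifts of a fixed object of $\Db(X)$ to $\T_{M^{\oplus m}}$ have arbitrarily large endomorphism complexes as $m$ grows. This proves Theorem \ref{thm1}. The main external input is a theorem of Efimov \cite{Efi20}.

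One might try to repair the predictions by admitting only $X$-linear resolutions, meaning module categories over $\Perf(X)$. We show in Section \ref{sec4} that this does not help.

\begin{introthm}[Theorem \ref{surfthm}]\label{thm2}
Let $X$ be a singular normal projective surface with rational singularities. No categorical resolution of $X$ is dominated by all $X$-linear categorical resolutions.
\end{introthm}

Proposition \ref{crepprop} gives $X$-linear counterexamples to (C) in higher dimensions. In Section \ref{sec5} we restrict the resolutions further, to weakly crepant ones given by torsion free algebras, and drop all compatibility conditions on the embeddings. This disproves (B).

\begin{introthm}[Theorem \ref{orderthm}]\label{thm3}
There is a K3 surface $X$ with Du Val singularities, a finite cover $f:A\to X$ by an abelian surface, and coherent torsion free $\OO_X$-algebras $\B_0=\mathcal{E}nd_X(f_*\OO_A),\B_1,\B_2,\dots$ with the following properties.
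\begin{enumerate}
\item Each $\on{coh}(\B_m)$ has finite homological dimension. Its bounded derived category is an $X$-linear, weakly crepant categorical resolution and has $\Db(X)$ as a Verdier quotient.
\item For $m\neq n$ there is no $k$-linear, exact, fully faithful functor $\Db(\on{coh}\B_m)\to\Db(\on{coh}\B_n)$.
\end{enumerate}
\end{introthm}

Our results do not affect the conjecture that two crepant resolutions of a variety are derived equivalent; see Remark \ref{openrem}.

\section{Preliminaries}\label{sec1}

This section fixes the terminology and collects known results.

\subsection{Smooth and proper categories}

We work over $k=\mathbb{C}$. A \emph{category} is a small, idempotent complete, $k$-linear stable $\infty$-category. The reader may equally think of pretriangulated dg-categories. Functors are exact and $k$-linear. We write $\hom(a,b)$ for the complex of morphisms, $\on{Hom}(a,b)$ for its zeroth cohomology and
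\[ h(a,b)=\sum_i\dim H^i\hom(a,b)\,.\]
An \emph{embedding} is a $k$-linear, exact, fully faithful functor between homotopy categories. It need not lift to the $\infty$-categories.

A category $\T$ is \emph{proper} if all $h(a,b)$ are finite. A proper category is \emph{smooth} if $\id_\T$ lies in the thick subcategory of $\on{Fun}(\T,\T)$ generated by the functors $\hom(a,-)\otimes b$. A smooth and proper category has a generator. We call it \emph{geometric} if it admits a fully faithful functor to the derived category of a smooth projective variety. We use the following facts.

\begin{enumerate}
\item[(F1)] Let $\T$ be smooth and proper. An object $w$ of $\on{Ind}(\T)$ lies in $\T$ if and only if $h(t,w)<\infty$ for all $t\in\T$ \cite[Lemma 2.8]{TV07}. Hence $\T$ has a Serre functor and every functor $\T\to\Perf(k)$ is corepresentable.
\item[(F2)] An embedding of a smooth and proper category into a proper category has admissible image \cite{BV03}.
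\item[(F3)] Let $X$ be a projective scheme. Then $\Dqc(X)=\on{Ind}\Perf(X)$ has a compact generator $q$ \cite{BV03}. An object $N\in\Dqc(X)$ lies in $\Db(X)=\Db(\on{coh}X)$ if and only if $h(q,N)<\infty$ \cite{BNP17}.
\item[(F4)] If $\Phi:\mathcal{C}\to\mathcal{C}'$ is a functor between geometric categories, then the glued category of triples $(c,c',\Phi c\to c')$ is geometric \cite[Theorem 4.15]{Orl16}.
\end{enumerate}

Let $\chi$ be the Euler form on the Grothendieck group of a smooth and proper category $\T$. Its left and right kernels agree by Serre duality. We denote the quotient by $K_{\mathrm{num}}(\T)$. For the derived category of a smooth projective variety, this group is free of finite rank.

\begin{lemma}\label{numlem}
Let $\varepsilon:\T\to\T'$ be an embedding of smooth and proper categories whose numerical Grothendieck groups are free of the same finite rank. Then $\varepsilon$ induces an injective map $K_{\mathrm{num}}(\T)\to K_{\mathrm{num}}(\T')$ which preserves $\chi$ and has finite cokernel.
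\end{lemma}

\begin{proof}
Lift a basis of $K_{\mathrm{num}}(\T)$ to classes $t_i\in K_0(\T)$. The classes $\varepsilon t_i$ have the same nondegenerate Gram matrix, so they form a basis of $K_{\mathrm{num}}(\T')\otimes\mathbb{Q}$. If $u$ is numerically trivial, then $\chi(\varepsilon t_i,\varepsilon u)=0$ for all $i$, so $\varepsilon u$ is numerically trivial.
\end{proof}

\subsection{Categorical resolutions}

Let $X$ be a projective scheme and $\pi^*:\Perf(X)\to\T$ a categorical resolution. The extension $\pi^*:\Dqc(X)\to\on{Ind}(\T)$ is fully faithful and has a colimit preserving right adjoint $\pi_*$. By (F3), $\pi_*$ restricts to a functor $\T\to\Db(X)$. We call $\K=\{t\in\T:\pi_*t\simeq0\}$ the \emph{kernel} of the resolution. For example, if $X$ has rational singularities and $Y\to X$ is a projective resolution, then $\Db(Y)$ is a categorical resolution.

\begin{definition}
The resolution $\T$ is called
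\begin{itemize}
\item \emph{localizing} if $\T/\K\to\Db(X)$ is an equivalence up to direct summands,
\item \emph{$X$-linear} if $\T$ is a $\Perf(X)$-module category and $\pi^*$ is a module functor,
\item \emph{weakly crepant} if $\hom(t,\pi^*p)\simeq\hom(\pi_*t,p)$, naturally in $t\in\T$ and $p\in\Perf(X)$.
\end{itemize}
A resolution $\T'$ with pushforward $\pi'_*$ \emph{dominates} $\T$ if there is an embedding $\varepsilon:\T\to\T'$ such that $\pi'_*\varepsilon t\simeq\pi_*t$ for every object $t$.
\end{definition}

We do not ask the last equivalences to be natural, which only strengthens our results. By adjunction, a fully faithful functor which commutes with the pullbacks also exhibits a domination.

\begin{lemma}\label{efilem}
Every projective scheme $X$ has a geometric, localizing categorical resolution whose kernel is generated, as a thick subcategory, by one object.
\end{lemma}

\begin{proof}
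By the main theorem of \cite{Efi20}, there is a smooth proper variety $V$ and a functor $Q:\T=\Db(V)\to\Db(X)$ which is a Verdier localization up to direct summands and whose kernel is generated by one object. The category $\T$ is geometric, since $V$ receives a birational morphism from a smooth projective variety.

For $p\in\Perf(X)$, the functor $\hom(p,Q-)$ is corepresented by an object $\pi^*p$, by (F1). This defines a functor $\pi^*$ and a unit $\eta:p\to Q\pi^*p$. Since $\pi^*p$ is left orthogonal to $\ker Q$, we have $\hom(\pi^*p,t)\simeq\hom(Q\pi^*p,Qt)$. Thus $\hom(\eta,Qt)$ is an equivalence for all $t$, and so $\eta$ is an equivalence. It follows that $\pi^*$ is fully faithful, with $\pi_*\simeq Q$.
\end{proof}

\section{Monadic adjunctions with square-zero twist}\label{sec2}

Throughout this section, $\T$ is a category and $M:\T\to\T$ is a functor with $M\circ M\simeq0$.

\subsection{The category of modules}

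\begin{construction}
Let $\T_M$ be the pullback of $\on{Fun}(\Delta^1,\T)\to\T\times\T$ along $(M,\id):\T\to\T\times\T$. Its objects are the pairs $e=(u,\alpha:Mu\to u)$. The forgetful functor $U:\T_M\to\T$ is conservative. For $e=(u,\alpha)$ and $e'=(u',\alpha')$ there is a fiber sequence
\begin{equation}\label{homseq}
\hom(e,e')\longrightarrow\hom(u,u')\xrightarrow{\ g\,\mapsto\,\alpha'\circ Mg-g\circ\alpha\ }\hom(Mu,u')\,,
\end{equation}
cf.~\cite[Proposition II.1.5]{NS18}. Define $F:\T\to\T_M$ by $Ft=(t\oplus Mt,\iota)$, where $\iota$ is the inclusion of $M(t\oplus Mt)\simeq Mt$ as the second summand.
\end{construction}

\begin{lemma}\label{adjlem}~
\begin{enumerate}
\item The inclusion $\id\to\id\oplus M=UF$ is the unit of an adjunction $F\dashv U$.
\item The counit fits into a fiber sequence of functors $FMU\to FU\to\id$.
\item The functor $F$ induces an isomorphism $K_0(\T)\cong K_0(\T_M)$.
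\end{enumerate}
\end{lemma}

\begin{proof}
For $e=Ft$, the second map in \eqref{homseq} restricts to $-\id$ on the summand $\hom(Mt,u')$. Hence $\hom(Ft,e')\to\hom(t,u')$ is an equivalence. This proves statement 1.

Let $C$ be the fiber of the counit. After applying $U$, the counit is split by the unit, so $UC\simeq MU$; cf.~\cite[Lemma 2.2]{Chr23}. Thus $UCC\simeq MMU\simeq0$, and $CC\simeq0$. Since $CC$ is the fiber of the counit $FUC\to C$, we obtain $C\simeq FUC\simeq FMU$. This proves statement 2.

On Grothendieck groups, $F$ is surjective by statement 2. It is injective because $UF=1+M$ has the inverse $1-M$.
\end{proof}

\begin{remark}
The adjunction $F\dashv U$ is the monadic adjunction of the square-zero extension monad $\id\oplus M$. Its twist is $M$ and its cotwist is $FMU$. For an autoequivalence $M$, the monadic adjunction of $\id\oplus M$ is spherical \cite[Section 4]{Chr23}. For $M\circ M\simeq0$, statement 2 shows instead that the free modules generate. Thus $\T_M$ agrees with the stable Kleisli category of \cite[Section 1.4]{Chr23}.
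\end{remark}

The smoothness in the next proposition is an instance of the familiar smoothness of tensor algebras, cf.~\cite{Kel11}.

\begin{proposition}\label{smoothprop}
If $\T$ is smooth and proper, then so is $\T_M$. In this case $F$ induces an isomorphism $K_{\mathrm{num}}(\T)\cong K_{\mathrm{num}}(\T_M)$, and
\begin{equation}\label{euler}
\chi(Fa,Fb)=\chi(a,b)+\chi(a,Mb)\,.
\end{equation}
If $\T$ is geometric, then so is $\T_M$.
\end{proposition}

\begin{proof}
Properness follows from \eqref{homseq}. Let $\Phi:\T\to\T_M$ be a functor. Since $\T$ is smooth, $\Phi U$ lies in the thick subcategory generated by the functors
\[\hom(a,U-)\otimes\Phi b\simeq\hom(Fa,-)\otimes\Phi b\,.\]
Taking $\Phi=F$ and $\Phi=FM$, Lemma \ref{adjlem} shows that $\T_M$ is smooth. Formula \eqref{euler} holds by adjunction. Since $1+M$ is an automorphism of $K_0(\T)$, it shows that $F$ identifies the left kernels of the two Euler forms.

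Let $\T$ be geometric. Applying (F4) twice, the category of diagrams
\[(Ms\to u,\quad s\to r\leftarrow u)\qquad\text{with }s,u,r\in\T\]
is geometric. Its full subcategory on which $s\to r$ and $u\to r$ are equivalences is equivalent to $\T_M$.
\end{proof}

\subsection{Modifying a categorical resolution}

\begin{proposition}\label{resprop}
Let $\T$ be a categorical resolution of $X$ with kernel $\K$, and suppose that $M(\T)\subset\K$.
\begin{enumerate}
\item The functor $F\pi^*$ makes $\T_M$ a categorical resolution, with pushforward $\pi_*U$ and kernel $\K_M=U^{-1}(\K)$.
\item The functor $U$ induces an equivalence $\T_M/\K_M\simeq\T/\K$.
\item If $\T$ and $M$ are $X$-linear, then so are $\T_M$, $U$ and $F$.
\item If $\T$ is weakly crepant and $M\pi^*\simeq0$, then $\T_M$ is weakly crepant.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\hom(F\pi^*p,F\pi^*p')\simeq\hom(\pi^*p,\pi^*p')\oplus\hom(p,\pi_*M\pi^*p')$, and the second summand vanishes. Together with Proposition \ref{smoothprop}, this gives statement 1.

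Both $F$ and $U$ preserve the kernels. The cofiber $M$ of the unit takes values in $\K$, and the fiber $FMU$ of the counit takes values in $\K_M$. This gives statement 2.

For statement 3, form the defining pullback in $\Perf(X)$-module categories. The left adjoint $F$ of the module functor $U$ is a module functor, because all objects of $\Perf(X)$ are dualizable.

For statement 4, apply \eqref{homseq} to $e'=F\pi^*p$, so that $u'=\pi^*p$. The last term is $\hom(\pi_*Mu,p)\simeq0$. Hence $\hom(e,F\pi^*p)\simeq\hom(\pi_*Ue,p)$.
\end{proof}

\section{Minimal categorical resolutions}\label{sec3}

\begin{theorem}\label{mainthm}
Let $X$ be a singular projective scheme. There are geometric, localizing categorical resolutions $\T_1,\T_2,\dots$ of $X$ such that every categorical resolution of $X$ is dominated by only finitely many of them.
\end{theorem}

If $X$ is smooth, then $\Perf(X)$ is a minimal resolution. Theorem \ref{mainthm} therefore implies Theorem \ref{thm1}. For the proof, we first show that every resolution contains an object which detects the singularities.

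\begin{lemma}\label{extlem}
Let $\T$ be a categorical resolution of a singular projective scheme $X$, let $g$ be a generator of $\T$ and let $N=\pi_*g$. Then $h(N,N)=\infty$.
\end{lemma}

\begin{proof}
Suppose that $h(N,N)<\infty$ and let $x\in X$ be a closed point. We show that $R=\OO_{X,x}$ is regular.

By smoothness, the identity of $\on{Ind}(\T)$ lies in the thick subcategory generated by $\hom(g,-)\otimes g$. Hence $\OO_x\simeq\pi_*\pi^*\OO_x$ lies in the thick subcategory of $\Dqc(X)$ generated by $V\otimes N$, where $V=\hom(g,\pi^*\OO_x)$.

The functor $\hom(g,\pi^*-)^\vee$ on $\Dqc(X)$ turns colimits into limits, so it is represented by an object $N'$. By (F3), $N'\in\Db(X)$. Since $V^\vee\simeq\hom(\OO_x,N')$, the spaces $H^i(V)$ are finite dimensional and vanish for $i\gg0$. The natural map
\[V\otimes N\simeq\bigoplus_iH^i(V)\otimes N[-i]\longrightarrow\prod_iH^i(V)\otimes N[-i]\]
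is an equivalence, as one sees by applying $\hom(q,-)$. It follows that $\hom(N,V\otimes N)$ has no cohomology in large degrees. The same then holds for $\hom(N,\OO_x)$. Hence the stalk $N_x$ is a perfect complex of $R$-modules.

The residue field $k$ of $R$ thus lies in the thick subcategory generated by $V\otimes R$, which is a sum of shifts of $R$. By induction on the number of cones, there is an $n\geq1$ with the following property: a composite of $n$ maps starting at $k$ vanishes if each of the maps is zero on cohomology. This applies to the canonical map from $k$ to the shifted $n$-th syzygy $\Omega^nk[n]$. Hence $k$ has finite projective dimension, and $R$ is regular.
\end{proof}

\begin{construction}\label{mainconstr}
Let $\T$ be a resolution as in Lemma \ref{efilem}, let $S$ generate its kernel $\K$, and let $q$ be a compact generator of $\Dqc(X)$. For $m\geq1$ set
\[M_m=\hom(\pi^*q,-)\otimes S^{\oplus m}:\T\longrightarrow\T\,.\]
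This functor takes values in $\K$ and vanishes on $\K$, so $M_m\circ M_m\simeq0$. By Propositions \ref{smoothprop} and \ref{resprop}, $\T_m=\T_{M_m}$ is a geometric, localizing resolution of $X$.
\end{construction}

\begin{proposition}\label{boundprop}
Let $N\in\Db(X)$ satisfy $h(N,N)=\infty$ and set $v=h(q,N)$. Every object $e\in\T_m$ with pushforward $N$ satisfies
\[m\leq2h(e,e)+4v^2+v+1\,.\]
\end{proposition}

\begin{proof}
Write $e=(u,\alpha)$ and $V=\hom(\pi^*q,u)\simeq\hom(q,N)$. Since $N\neq0$, we have $V\neq0$. Thus $S'=V\otimes S$ also generates $\K$. Consider the exact triangle
\[z[-1]\xrightarrow{\ \delta\ }S'^{\oplus m}\xrightarrow{\ \alpha\ }u\longrightarrow z\]
in $\T$, and set $c=h(z,u)$. Note that $\pi_*z\simeq\pi_*u\simeq N$. We proceed in three steps.

\medskip\noindent\textbf{a)} The complexes $\hom(z,u)$ and $\hom(e,e)$ are the fibers of two maps $\hom(u,u)\to\hom(S'^{\oplus m},u)$, namely
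\[g\mapsto-g\circ\alpha\qquad\text{and}\qquad g\mapsto\alpha\circ M_mg-g\circ\alpha\,.\]
Their difference factors through $\hom(V,V)$, so their ranks on total cohomology differ by at most $v^2$. Hence $c\leq h(e,e)+2v^2$. It now suffices to derive a contradiction from the assumption $m>2c+v+1$.

\medskip\noindent\textbf{b)} We show that $\alpha$ splits as a direct sum of $m$ maps. The matrix algebra $\on{Mat}_m(k)$ acts on $S'^{\oplus m}$. Consider the finite dimensional algebra
\[\Lambda=\{(g,\xi)\in\on{Hom}(u,u)\times\on{Mat}_m(k):\ g\circ\alpha=\alpha\circ\xi\}\,.\]
Its image in $\on{Mat}_m(k)$ is the kernel of the linear map
\[\on{Mat}_m(k)\longrightarrow\on{Hom}(z[-1],u),\qquad\xi\mapsto\alpha\circ\xi\circ\delta\,.\]
The image is therefore a subalgebra of codimension at most $c<m-1$. By Burnside's theorem, a proper subalgebra of $\on{Mat}_m(k)$ preserves a nonzero proper subspace of $k^m$, and so has codimension at least $m-1$. Hence $\Lambda\to\on{Mat}_m(k)$ is surjective.

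Lift the diagonal matrix units to orthogonal idempotents of $\Lambda$ with sum $1$. They yield a decomposition $u\simeq u_1\oplus\dots\oplus u_m$ in which $\alpha$ is the direct sum of maps $\alpha_i:S'\to u_i$. Accordingly, $z\simeq z_1\oplus\dots\oplus z_m$, where $z_i$ is the cone of $\alpha_i$.

\medskip\noindent\textbf{c)} At most $v$ indices $i$ satisfy $\pi_*u_i\neq0$. At most $c$ indices satisfy $\hom(z_i,u)\neq0$, and at most $c$ satisfy $\hom(z,u_i)\neq0$. There is thus an index $i$ with
\[u_i\in\K,\qquad\hom(z_i,u)\simeq0,\qquad\hom(z,u_i)\simeq0\,.\]
By the triangle $S'\to u_i\to z_i$, the objects $u_i$ and $z_i$ lie in $\K$ and generate it. We can therefore form $\T/\K$ in two steps.

First take the Verdier quotient by $u_i$. This does not change the morphisms out of $z$ or its summand $z_i$, as both are left orthogonal to $u_i$. In particular, $u$ remains right orthogonal to $z_i$. The subsequent quotient by $z_i$ therefore does not change the morphisms into $u$. Since $\T$ is localizing, we obtain
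\[\hom_\T(z,u)\simeq\hom_{\T/\K}(z,u)\simeq\hom(N,N)\,.\]
The left side has finite total dimension and the right side does not. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Take the resolutions $\T_m$ of Construction \ref{mainconstr}. Let $\mathcal{R}$ be any categorical resolution, $g$ a generator of $\mathcal{R}$ and $N$ the pushforward of $g$. By Lemma \ref{extlem}, $h(N,N)=\infty$. If $\varepsilon:\mathcal{R}\to\T_m$ exhibits a domination, then $\varepsilon g$ has pushforward $N$ and $h(\varepsilon g,\varepsilon g)=h(g,g)$. Proposition \ref{boundprop} bounds $m$ in terms of $g$.
\end{proof}

\section{Linear categorical resolutions}\label{sec4}

The functors $M_m$ above are in general not $X$-linear. Linear functors arise as follows. Let $Z\to X$ be a projective resolution and $x\in X$ a closed point. Let $\Perf(X)$ act on $\Perf(k)$ through the fiber at $x$. For a point $z\in Z$ over $x$, the derived fiber functor $t\mapsto t|_z$ is $X$-linear. For a morphism $\nu:\mathbb{P}^1\to Z$ into the fiber over $x$, the functor $V\mapsto V\otimes\nu_*\OO(-1)$ is $X$-linear by the projection formula. Hence
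\begin{equation}\label{linfun}
t\longmapsto t|_z\otimes\nu_*\OO(-1)
\end{equation}
is an $X$-linear endofunctor of $\Db(Z)$. It takes values in the kernel of the pushforward.

\subsection{Surfaces with rational singularities}

Let $X$ be a singular normal projective surface with rational singularities, and let $\pi:Y\to X$ be its minimal resolution in the classical sense. The next lemma shows that $\Db(Y)$ is the only candidate for a minimal categorical resolution. Its proof is a local form of an argument of Kawatani and Okawa \cite{KO15}.

\begin{lemma}\label{kolem}
If $\varepsilon:\mathcal{R}\to\Db(Y)$ exhibits a domination of categorical resolutions, then $\varepsilon$ is an equivalence.
\end{lemma}

\begin{proof}
The image $\mathcal{I}$ of $\varepsilon$ is admissible by (F2). Every perfect complex on $X$ is the pushforward of an object of $\mathcal{I}$. In particular, $\mathcal{I}$ contains an object of rank one. It suffices to show that $\OO_y\in\mathcal{I}$ for all closed points $y\in Y$, since then $\mathcal{I}^\perp=0$.

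Let $y$ lie outside the exceptional locus. An object of $\mathcal{I}$ with pushforward $\OO_{\pi(y)}$ agrees with $\OO_y$ away from the exceptional locus, so it has $\OO_y$ as a direct summand. Thus $\OO_y\in\mathcal{I}$. It follows that all objects of $\mathcal{I}^\perp$ are supported on the exceptional locus.

Now let $y$ lie in the exceptional locus. Consider the exact triangle
\[t\longrightarrow\OO_y\longrightarrow b\xrightarrow{\ \delta\ }t[1]\]
with $t\in\mathcal{I}$ and $b\in\mathcal{I}^\perp$. Let $W\subset Y$ be the preimage of an affine open set containing all singular points. The bundle $\omega_Y$ has nonnegative degree on the exceptional curves. By \cite[Theorem 12.1]{Lip69}, it has a section $\sigma$ over $W$ with $\sigma(y)\neq0$. Since $b$ is supported in $W$, Serre duality gives
\[\on{Hom}_W(b,t\otimes\omega_Y[1])\cong\on{Hom}_Y(b,t\otimes\omega_Y[1])\cong\on{Hom}_Y(t,b[1])^\vee=0\,.\]
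Hence $\sigma\circ\delta=0$, and $\delta$ vanishes in a neighborhood of $y$. There we have $\OO_y\simeq t\oplus b$, so $y$ lies outside the support of $t$ or of $b$.

In the first case $\OO_y$ is a summand of $b$ and lies in $\mathcal{I}^\perp$. This is impossible, as $\mathcal{I}$ contains an object of rank one. In the second case $\OO_y$ is a summand of $t$ and lies in $\mathcal{I}$.
\end{proof}

\begin{theorem}\label{surfthm}
There is a geometric, $X$-linear categorical resolution $\T'$ which does not dominate $\Db(Y)$. Consequently, no categorical resolution of $X$ is dominated by both $\Db(Y)$ and $\T'$.
\end{theorem}

\begin{proof}
The second statement follows from the first by Lemma \ref{kolem}. Recall that the exceptional curves of any resolution of $X$ are smooth and rational. Choose an exceptional curve $C_0\subset Y$ and set
\[s=\OO_{C_0}(-1),\qquad d=\chi(s,s)=-C_0^2>0,\qquad c=\chi(s,\OO_Y)\,.\]

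\noindent\textbf{a)} We construct a resolution $Z\to X$. Over each singular point $x$, blow up $Y$ successively $d+1$ times. The first center is a point over $x$. Each later center lies on the newest exceptional curve and on no other. Let $E_x\subset Z$ be the last exceptional curve, and choose a point $z_x\in E_x$ lying on no other exceptional curve. Let $\mathcal{C}$ be the set of exceptional curves of $Z\to X$ other than the $E_x$.

Let $L$ be the negative definite lattice spanned by all exceptional curves of $Z\to X$. The set $\Sigma=\{v\in L:-v^2=d\}$ is finite. We claim that no $v\in\Sigma$ is orthogonal to all curves in $\mathcal{C}$. Such a $v$ would satisfy $v\cdot E_x\neq0$ for some $x$. Let $e_1,\dots,e_{d+1}=E_x$ be the total transforms of the curves created over $x$. They are orthonormal for the negative of the intersection form, and $e_i-e_{i+1}\in\mathcal{C}$. Thus $v\cdot e_i=v\cdot E_x$ for all $i$. This gives $-v^2\geq d+1$, which proves the claim.

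We can therefore choose a divisor $a=\sum_{C\in\mathcal{C}}m_CC$ with positive integer coefficients such that $v\cdot a\neq0$ for all $v\in\Sigma$. After replacing $a$ by a large multiple, we have
\begin{equation}\label{ineq}
K_Z\cdot v-a\cdot v\neq c\qquad\text{for all }v\in\Sigma\,.
\end{equation}

\noindent\textbf{b)} Write $x(C)$ for the image of $C$ in $X$, and define
\[M:\Db(Z)\to\Db(Z),\qquad Mt=\bigoplus_{C\in\mathcal{C}}t|_{z_{x(C)}}\otimes\OO_C(-1)^{\oplus m_C}\,.\]
This is a sum of functors of the form \eqref{linfun}. No point $z_x$ lies on a curve in $\mathcal{C}$, so $M\circ M\simeq0$. By Section \ref{sec2}, $\T'=\Db(Z)_M$ is a geometric, $X$-linear resolution.

Let $e$ lie in the kernel of $\T'$. Then $Ue$ is supported on the exceptional curves and $\chi(\OO_Z,Ue)=0$. Set $v(e)=c_1(Ue)\in L$. Since $Ue$ has rank zero, the class of $MUe$ in $K_0$ vanishes. Hence $[e]=[FUe]$ by Lemma \ref{adjlem}. For $e,e'$ in the kernel, formula \eqref{euler} and Riemann--Roch give
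\begin{equation}\label{rr}
\chi(e,e')=-v(e)\cdot v(e'),\qquad\chi(e,F\OO_Z)=K_Z\cdot v(e)-a\cdot v(e)\,.
\end{equation}

\noindent\textbf{c)} Suppose that $\varepsilon:\Db(Y)\to\T'$ exhibits a domination. Then $e=\varepsilon s$ lies in the kernel, and $v(e)\in\Sigma$ by \eqref{rr}. The pushforward of $\varepsilon\OO_Y$ is $\OO_X$. By adjunction we obtain a map $F\OO_Z\to\varepsilon\OO_Y$ whose cone $b$ lies in the kernel.

Both $\chi(\varepsilon\OO_Y,e)=\chi(\OO_Y,s)$ and $\chi(F\OO_Z,e)$ vanish, so $\chi(b,e)=0$. By \eqref{rr}, the Euler form is symmetric on the kernel, so $\chi(e,b)=0$. Therefore
\[K_Z\cdot v(e)-a\cdot v(e)=\chi(e,F\OO_Z)=\chi(e,\varepsilon\OO_Y)=c\,,\]
contradicting \eqref{ineq}.
\end{proof}

\subsection{Crepant resolutions}

\begin{proposition}\label{crepprop}
Let $\pi:Y\to X$ be a projective crepant resolution of a normal Gorenstein projective variety. Suppose that some fiber of $\pi$ contains a rational curve $C$ and a point $y\notin C$. Then there is a geometric, $X$-linear categorical resolution which does not dominate $\Db(Y)$.
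\end{proposition}

\begin{proof}
Let $\nu:\mathbb{P}^1\to Y$ be the normalization of $C$, let $S=\nu_*\OO(-1)$ and let $Mt=t|_y\otimes S$. Then $M\circ M\simeq0$, and $\T'=\Db(Y)_M$ is a geometric, $X$-linear resolution. With $n=\dim Y$, consider the linear form
\[\varphi(e)=\chi(e,F\OO_Y)-(-1)^n\chi(F\omega_Y^{-1},e)\]
on $K_{\mathrm{num}}(\T')$. Since $\omega_Y=\pi^*\omega_X$, we have $\chi(\omega_Y^{-1},Mt)=0$. By \eqref{euler} and Serre duality, $\varphi(Ft)=\chi(t,S)$. This is nonzero for an ample line bundle $t$.

Suppose that $\varepsilon:\Db(Y)\to\T'$ exhibits a domination. By Lemma \ref{numlem}, its image spans $K_{\mathrm{num}}(\T')\otimes\mathbb{Q}$. For $p\in\Perf(X)$ and $t\in\Db(Y)$ we have
\[\chi(F\pi^*p,\varepsilon t)=\chi(p,\pi_*t)=\chi(\varepsilon\pi^*p,\varepsilon t)\,.\]
Hence $F\pi^*p$ and $\varepsilon\pi^*p$ are numerically equivalent. Taking $p=\OO_X$ and $p=\omega_X^{-1}$, Serre duality on $Y$ gives $\varphi(\varepsilon t)=0$ for all $t$. Thus $\varphi=0$, a contradiction.
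\end{proof}

\section{Orders on a singular K3 surface}\label{sec5}

Let $A=(\mathbb{C}/\mathbb{Z}[i])^2$, and let a generator of $G=\mathbb{Z}/4$ act on $A$ by $(i,-i)$. The quotient $f:A\to X=A/G$ has Du Val singularities, and its minimal resolution $Y$ is a K3 surface. Let $\T=\Db(\on{coh}^GA)$, with $\pi^*=f^*$ and $\pi_*=(f_*-)^G$. This is an $X$-linear categorical resolution with the following properties.
\begin{itemize}
\item There is an equivalence $\T\simeq\Db(Y)$ by the McKay correspondence \cite{BKR01}. In particular, $\T$ is geometric.
\item The Serre functor of $\T$ is $[2]$. Hence its Euler form is symmetric. Since $\omega_X\cong\OO_X$, Serre duality also shows that $\T$ is weakly crepant.
\item The exact functor $\on{coh}^GA\to\on{coh}X$ has a fully faithful left adjoint, so it is a Serre quotient. Thus $\T/\K\simeq\Db(X)$ by \cite[Theorem 3.2]{Miy91}.
\end{itemize}

\begin{construction}\label{k3constr}
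Let $\theta$ be a faithful character of $G$. For $j\in\mathbb{Z}/4$ set $P_j=\OO_A\otimes\theta^j$ and $S_j=\OO_0\otimes\theta^j$, where $0\in A$ is the origin. Let $\lambda(t)=\hom(t,S_3)^\vee$ be the multiplicity space of $\theta^3$ in the derived fiber $t|_0$. For $m\geq0$ define
\[M_mt=\lambda(t)\otimes S_1^{\oplus m}[-1]\,.\]
Like \eqref{linfun}, this functor is $X$-linear and takes values in $\K$.

The cotangent space at the origin is $\theta\oplus\theta^{-1}$. By the Koszul resolution, only the characters $1,\theta,\theta^2$ occur in $S_1|_0$. Hence $\lambda(S_1)\simeq0$ and $M_m\circ M_m\simeq0$. The group acts trivially on $(\pi^*p)|_0$, so $M_m\pi^*\simeq0$. By Section \ref{sec2}, $\T_m=\T_{M_m}$ is a geometric, $X$-linear, weakly crepant resolution with Verdier quotient $\Db(X)$. Note that $\T_0=\T$.
\end{construction}

\begin{lemma}\label{orderlem}
There is a coherent torsion free $\OO_X$-algebra $\B_m$ with $\T_m\simeq\Db(\on{coh}\B_m)$ such that $\on{coh}\B_m$ has homological dimension at most $5$. Moreover, $\B_0\cong\mathcal{E}nd_X(f_*\OO_A)$.
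\end{lemma}

\begin{proof}
For objects $e,e'$ of an $X$-linear category, define $\sHom(e,e')\in\Dqc(X)$ by $\hom(p,\sHom(e,e'))\simeq\hom(p\otimes e,e')$. For $e\in\T_m$, the complex $\sHom(FP_j,e)\simeq\sHom(P_j,Ue)$ is the $\theta^j$-isotypic part of $f_*Ue$.

We have $UFP_j=P_j$ for $j\neq3$, and $UFP_3=P_3\oplus S_1^{\oplus m}[-1]$. The surjection $P_1^{\oplus m}\to S_1^{\oplus m}$ thus defines by adjunction a map $FP_1^{\oplus m}\to FP_3[1]$. Its fiber $Q$ fits into an exact triangle
\begin{equation}\label{qtri}
FP_3\longrightarrow Q\longrightarrow FP_1^{\oplus m}\,.
\end{equation}
We have $UQ\simeq P_3\oplus\ker(P_1\to S_1)^{\oplus m}$. Set $E=FP_0\oplus FP_1\oplus FP_2\oplus Q$. Then $UE$ is a torsion free sheaf, so each $\sHom(FP_j,E)$ is a coherent torsion free sheaf in degree zero. By \eqref{qtri}, $\sHom(Q,E)$ is an extension of two such sheaves. Hence $\B_m=\sHom(E,E)$ is a coherent torsion free sheaf of algebras.

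The objects $p\otimes P_j$ with $p\in\Perf(X)$ generate $\T$, because $f$ is affine. By \eqref{qtri} and Lemma \ref{adjlem}, the objects $p\otimes E$ generate $\T_m$. The right adjoint
\[\sHom(E,-):\on{Ind}(\T_m)\longrightarrow\Dqc(X)\]
of $-\otimes E$ is therefore conservative. It is $X$-linear and preserves colimits. By the Barr--Beck theorem \cite[4.7.3.5]{HA}, it identifies $\on{Ind}(\T_m)$ with the derived category of quasi-coherent $\B_m$-modules. By (F1) and (F3), this restricts to an equivalence $\T_m\simeq\Db(\on{coh}\B_m)$.

Let $e,e'\in\T_m$ correspond to coherent modules. By \eqref{qtri}, $Ue$ and $Ue'$ have cohomology in degrees $[-1,0]$. Hence $M_mUe$ has cohomology in degrees $[-2,1]$. Since $\on{coh}^GA$ has homological dimension $2$, the sequence \eqref{homseq} gives $\on{Ext}^i(e,e')=0$ for $i>5$.

Finally, $\B_0$ is the skew group algebra $f_*\OO_A\rtimes G$. Its natural map to $\mathcal{E}nd_X(f_*\OO_A)$ is an isomorphism outside the finitely many singular points. Both sheaves are reflexive, so it is an isomorphism.
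\end{proof}

\begin{theorem}\label{orderthm}
The categories $\T_m\simeq\Db(\on{coh}\B_m)$ are geometric, $X$-linear, weakly crepant resolutions with Verdier quotient $\Db(X)$. If there is an embedding $\T_m\to\T_n$, then $m=n$.
\end{theorem}

\begin{proof}
Only the last statement remains to be shown. Identify all numerical Grothendieck groups with $K_{\mathrm{num}}(\T)$ using $F$. Set $\ell_j=\chi(-,S_j)$. By \eqref{euler}, the Euler form of $\T_m$ is
\[\chi_m(a,b)=\chi(a,b)-m\,\ell_1(a)\ell_3(b)\,.\]
The map $b\mapsto b-m\,\ell_3(b)[S_1]$ is unipotent, as $\ell_3(S_1)=0$. Thus all $\chi_m$ have the same discriminant. By Lemma \ref{numlem}, an embedding $\T_m\to\T_n$ induces an isometry onto a sublattice of finite index. Comparing discriminants, the index is one.

It therefore suffices to recover $m$ from the lattice. Since $\chi$ is symmetric, we have
\[\chi_m(b,a)-\chi_m(a,b)=m\bigl(\ell_1(a)\ell_3(b)-\ell_1(b)\ell_3(a)\bigr)\,.\]
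This is always divisible by $m$, and it equals $m$ for $a=[P_1]$ and $b=[P_3]$. Its values thus generate the subgroup $m\mathbb{Z}$. Hence $m=n$.
\end{proof}

This completes the proof of Theorem \ref{thm3}. The case $m=0$, $n=1$ contradicts (B). Since $\T_0\simeq\Db(Y)$, it also contradicts (C), whatever compatibility one requires of the embedding.

\begin{corollary}
No nonzero smooth and proper category embeds into both $\Db(\on{coh}\B_0)$ and $\Db(\on{coh}\B_1)$.
\end{corollary}

\begin{proof}
The image of such a category in $\T_0\simeq\Db(Y)$ is admissible. Since the Serre functor is a shift, the image is an orthogonal direct factor. Since $Y$ is connected, it is all of $\T_0$ \cite[Example 3.2]{Bri99}. Thus $\T_0$ embeds into $\T_1$, contradicting Theorem \ref{orderthm}.
\end{proof}

\begin{remark}\label{openrem}
Our results leave two related conjectures untouched. The first says that the derived category of a crepant resolution embeds into that of every resolution by a variety. The second says that any two strongly crepant categorical resolutions are equivalent. For $m>0$, the resolutions of Construction \ref{k3constr} are not strongly crepant, since their Euler forms are not symmetric. We also do not know whether Theorem \ref{thm2} extends to all singular varieties. The simplest case not covered by Proposition \ref{crepprop} is a threefold whose singularities are ordinary double points.
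\end{remark}

\end{document}
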